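# The exact curvature condition for the mean curvature flow of area decreasing maps, and a flow that is sharp at the Hopf fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the necessary and sufficient curvature condition under which graphical mean curvature flow preserves area decreasing maps and exists for all time, in every dimension and codimension. We prove convergence to a constant map under hypotheses weaker than those of Savas-Halilaj–Smoczyk, Tsai–Tsui–Wang and Lee–Tam–Wan. The exact condition fails for the Hopf fibrations. To reach them we introduce a different flow, which shows that they minimize the Lipschitz constant among all homotopically nontrivial maps.

## 1. Introduction

Throughout, $(M^m,g)$ and $(N^n,h)$ are closed connected Riemannian manifolds, $m,n\ge2$, and $\ell=\min(m,n)$. Maps are smooth unless stated otherwise. The singular values of $df$ are $\lambda_1\ge\lambda_2\ge\cdots$, with $\lambda_k=0$ for $k>\ell$. We call $f$ *area decreasing* if $\lambda_1\lambda_2<1$ everywhere, and *essential* if it is not null-homotopic.

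### Known results

Extending work of Wang [Wa], Tsui–Wang [TW] and Lee–Lee [LL], Savas-Halilaj and Smoczyk [SS] proved that the mean curvature flow of the graph of an area decreasing map stays area decreasing, exists for all time and converges to a constant map, provided that

- **(K1)** $\sec_M>-\sigma$, $\mathrm{Ric}_M\ge(m-1)\sigma$ and $\sec_N\le\sigma$ for some $\sigma>0$.

Let $\kappa_M,\kappa_N$ be the minima of the sectional curvatures, and let $\tau_N=\max\sec_N$. The best later conditions known to us for fixed metrics and arbitrary codimension are

- **(K2)** $\kappa_M>0$ and $(\ell-1)\tau_N\le(2m-\ell-1)\kappa_M$;
- **(K3)** $\kappa_M+\kappa_N>0$ and $\min\mathrm{Ric}_M-\max\mathrm{Ric}_N+(m-\ell)\kappa_M+(n-\ell)\kappa_N\ge0$.

Tsai, Tsui and Wang [TTW] proved convergence under versions of these with $m\ge n$. Lee, Tam and Wan [LTW] proved null-homotopy under (K2) or (K3) for $m,n\ge3$, with rigidity when $\lambda_1\lambda_2\le1$. They also treat flows coupled with Ricci flow, which we do not consider.

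For $n=2$, Assimos, Savas-Halilaj and Smoczyk [ASS] proved long-time existence when the bi-Ricci curvature of $M$ is at least $\tau_N$. They proved convergence to a constant if moreover $\mathrm{Ric}_M\ge\max(0,\tau_N)$ and $\mathrm{Ric}_M>0$ somewhere.

For $1$-Lipschitz maps, Lee and Wan [LW] obtained a rigidity theorem when $\sec_N>0$ and $\min\mathrm{Ric}_M\ge\max\mathrm{Ric}_N$. None of these results reaches the Hopf fibrations, a gap noted in [LTW]. By a metric argument, DeTurck, Gluck and Storm [DGS] showed that the Hopf fibrations of spheres minimize the Lipschitz constant among maps *with nonzero Hopf invariant*. See [PT] for classical results on spheres.

### New results

A *frame* is a pair of orthonormal bases, $(e_i)$ of some $T_xM$ and $(v_\alpha)$ of some $T_yN$. Write $K^M_{ik}$ and $K^N_{ik}$ for the sectional curvatures of their coordinate planes, and put
$$\mathrm{Ric}_i=\mathrm{Ric}_M(e_i,e_i),\qquad W_{ik}=K^M_{ik}+K^N_{ik},\qquad \Sigma_i^r=\sum_{k\le r,\ k\ne i}W_{ik}.$$
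Consider the following conditions, each required for all frames:
$$\Sigma_1^r+\Sigma_2^r\le2\,\mathrm{Ric}_1+2\,\mathrm{Ric}_2\qquad(2\le r\le\ell),\tag{A}$$
$$\Sigma_1^r\le5\,\mathrm{Ric}_1+\mathrm{Ric}_2\qquad(3\le r\le\ell).\tag{C}$$

**Theorem A.**

(a) *Condition (A) holds if and only if the mean curvature flow of the graph of every area decreasing map $M\to N$ exists for all time and consists of graphs of area decreasing maps.*

(b) *If $\mathrm{Ric}_M>0$ and (A), (C) hold, every such flow converges smoothly and exponentially fast to a constant map.*

(c) *Suppose that $\mathrm{Ric}_M>0$, that (A) holds, and that (A) holds strictly when $K^N$ is replaced by $0$. Then every area decreasing map $M\to N$ is null-homotopic.*

The last hypothesis of (c) is automatic if $\sec_N>0$ at some point.

Each of (K1), (K2), (K3) implies the hypotheses of (b), and the converse fails (Section 5). For $n=2$, (A) is the bi-Ricci condition of [ASS] and (C) is empty. So when $\mathrm{Ric}_M>0$, part (b) removes their hypothesis $\mathrm{Ric}_M\ge\tau_N$. In the terms of [SS] we obtain:

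**Corollary 1.** *The theorem of [SS] remains true if $\sec_M>-\sigma$ is weakened to*
$$\sec_M(u\wedge w)+\sec_M(v\wedge w)\ge-2\sigma\quad\text{for all orthonormal }u,v,w.$$
*For $m=3$ this follows from the Ricci bound, so the hypothesis on $\sec_M$ can be deleted.*

For maps from the unit sphere $S^m$ to a sphere $S^n$ of curvature $\sigma$, with $m\ge n$, condition (A) says $(n-1)\sigma\le2m-n-1$. Thus the constant of [TTW] is the exact limit for preserving the area decreasing condition. To pass it, we replace the coefficient $(1+df^*df)^{-1}$ of mean curvature flow and consider
$$\partial_tf=\operatorname{tr}\big((1+8\,df^*df)^{-1/2}\,\nabla df\big).\tag{1}$$
With $x^+=\max(x,0)$, the relevant condition is that, for all frames,
$$\sum_{k=2}^r(K^N_{1k})^+\le\mathrm{Ric}_1+2\sum_{k=r+1}^mK^M_{1k}\qquad(2\le r\le\ell).\tag{B}$$

**Theorem B.** *Assume $\mathrm{Ric}_M>0$ and (B).*

(a) *If $\operatorname{Lip}f_0<1$, the flow (1) exists for all time and converges smoothly to a constant map.*

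(b) *If (B) is strict for $r<\ell$, every essential map with $\operatorname{Lip}f_0\le1$ has $\lambda_1=\dots=\lambda_\ell=1$ everywhere.*

**Corollary 2.** *Let $m\ge n$, $\kappa_M>0$, $\kappa_N\ge0$ and*
$$\max\mathrm{Ric}_N\le\min\mathrm{Ric}_M+2(m-n)\kappa_M.$$
*Then every essential Lipschitz map has $\operatorname{Lip}f\ge1$, and a smooth one with equality is a Riemannian submersion. In particular:*

(i) *The Hopf fibrations $S^{2k+1}\to\mathbb{CP}^k$, $S^{4k+3}\to\mathbb{HP}^k$, $S^{15}\to S^8(\frac12)$ and $\mathbb{CP}^{2k+1}\to\mathbb{HP}^k$ minimize the Lipschitz constant among all essential maps.*

(ii) *An essential map $S^m\to S^n$ of unit spheres satisfies $(\operatorname{Lip}f)^2\ge\frac{3m-2n-1}{n-1}$. Hence $\operatorname{Lip}f\ge2$ whenever $m\ge2n-1$.*

The coefficient of $(m-n)\kappa_M$ is twice that in (K3), and by (i) it is optimal. Part (i) covers classes of Hopf invariant zero, such as the torsion in $\pi_7(S^4)$ and $\pi_{15}(S^8)$. For these, [TTW] gives $\operatorname{Lip}f\ge\sqrt3$ between unit spheres, and we obtain $2$.

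We do not know whether (C) can be omitted from Theorem A(b), or whether the homotopy conclusion of Theorem B holds for all area decreasing maps.

## 2. A class of flows and a continuation criterion

Let $T=df^*df$, and let $a(x)$ be $(1+x)^{-1}$ or $(1+8x)^{-1/2}$. Write $a^{jk}$ for the components of $a(T)$, and consider
$$\partial_tf=a^{jk}\nabla df(e_j,e_k),\qquad L=a^{jk}\nabla_j\nabla_k,\tag{2}$$
with the connections of $g$ and $h$. The principal symbol is scalar, so short-time existence, uniqueness and continuous dependence are standard. For $a=(1+x)^{-1}$, the graphs move by mean curvature up to tangential diffeomorphisms.

At a point, choose a frame with $df(e_i)=\lambda_iv_i$. Put $f^\alpha_{jk}=\langle\nabla df(e_j,e_k),v_\alpha\rangle$, taken to be zero for $\alpha>n$. Set $a_k=a(\lambda_k^2)$ and
$$b_{jk}=-\frac{a_j-a_k}{\lambda_j^2-\lambda_k^2},\qquad R_i=\sum_{k\ne i}a_k\big(K^M_{ik}-\lambda_k^2K^N_{ik}\big).$$
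Here $b_{jk}=-a'(\lambda_j^2)$ if $\lambda_j=\lambda_k$. Latin indices run up to $m$, and terms with a factor $\lambda_k$, $k>\ell$, are zero. We have
$$\nabla_kT_{ij}=\lambda_if^i_{jk}+\lambda_jf^j_{ik},\qquad\nabla_ia^{jk}=-b_{jk}\nabla_iT_{jk}.$$
With $f_i=df(e_i)$, differentiating (2) and applying the Ricci identity gives
$$(\nabla_t-L)f_i=(\nabla_ia^{jk})\nabla df(e_j,e_k)+\sum_ka_k\big[R^N(f_i,f_k)f_k-df(R^M(e_i,e_k)e_k)\big].$$
Therefore
$$\tfrac12\big((\partial_t-L)T\big)_{ii}=-G_i-\lambda_i^2R_i,\qquad G_i=\sum_{\alpha,k}a_k(f^\alpha_{ik})^2+2\sum_{j,k}b_{jk}\lambda_i\lambda_jf^i_{jk}f^j_{ik}.\tag{3}$$

We have no monotonicity formula for (1), so we need a substitute for White's regularity theorem. Call a compact set $\mathcal K$ of $n\times m$ matrices *admissible* if there are $\delta>0$ and a smooth function $\Psi$ near $\mathcal K$ such that every Euclidean solution $u$ of (2) with $Du\in\mathcal K$ satisfies
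$$(\partial_t-L)\Psi(Du)\le-\delta|D^2u|^2.$$

**Lemma 3.** *If $u:\mathbb R^m\times(-\infty,0]\to\mathbb R^n$ is a smooth solution of (2) and $Du$ lies in an admissible set, then $Du$ is constant.*

The proof combines the Harnack argument of Hildebrandt–Jost–Widman [HJW] with an improvement of flatness in the manner of Savin [Sa]. It uses the Krylov–Safonov estimates for uniformly parabolic scalar operators [Li, Ch. VII]. These are the interior Hölder estimate and the weak Harnack inequality. The latter says that for compact $E\subset\{t<0\}$, every nonnegative supersolution $z$ on $\{t\le0\}$ satisfies $\|z\|_{L^p(E)}\le C\inf_Oz$. Here $p>0$, $C$ and the relative neighbourhood $O$ of the origin depend only on $E$, $m$ and the ellipticity constants.

*Proof. Step 1: the blow-down is linear.* Let $w$ be a bounded subsolution of $\partial_t-L$. Apply the weak Harnack inequality to $\sup w-w(Rx,R^2t)$. It shows that $w(Rx,R^2t)\to\sup w$ locally in measure as $R\to\infty$.

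Since $|(\partial_t-L)\partial_iu^\alpha|\le C|D^2u|^2$, both $\Psi(Du)$ and $K\Psi(Du)+\partial_iu^\alpha$ are bounded subsolutions for large $K$. Hence, for
$$u_R(x,t)=R^{-1}\big(u(Rx,R^2t)-u(0,0)\big),$$
the gradients $Du_R$ converge locally in measure to a constant matrix $P$.

The $u_R$ are uniformly Lipschitz in $x$. Comparing their components with the barriers $\eta+C\eta^{-1}(|x-x_0|^2+C(t-t_0))$ shows that they are uniformly $\frac12$-Hölder in $t$. So they subconverge locally uniformly, and every limit has the form $Px+\phi(t)$ with $\phi(0)=0$.

The subsolutions $\pm(u_R-Px)^\alpha-\eta(|x|^2+Ct)$ attain their maxima over $\overline B_1\times[t_0,t_1]$ on the parabolic boundary, and so do their limits. For the limits, the maximum must then be attained at $(0,t_0)$. Letting $\eta\to0$ shows that $\phi$ is constant. Thus $u_R\to Px$ locally uniformly.

*Step 2: improvement of flatness.* Fix $(x_0,t_0)$, let $Z_r=B_r(x_0)\times(t_0-r^2,t_0]$, and put
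$$e(r)=r^{-1}\min_l\sup_{Z_r}|u-l|,$$
where $l$ ranges over affine maps of $x$. We claim that there are $\theta\in(0,\frac12)$ and $\epsilon_0>0$ such that $e(r)\le\epsilon_0$ implies $e(\theta r)\le e(r)/2$.

Suppose that no $\epsilon_0$ works for the $\theta$ chosen below. Rescaling gives solutions $u_\nu$ on $Z_1$ which violate the conclusion, with best approximations $l_\nu$ and errors $0<\epsilon_\nu\to0$. We may assume $Dl_\nu\to P'$, where $|P'|$ is bounded in terms of $\sup|Du|$.

The maps $v_\nu=(u_\nu-l_\nu)/\epsilon_\nu$ satisfy $|v_\nu|\le1$ and $(\partial_t-L_\nu)v_\nu=0$, where $L_\nu$ has the coefficients determined by $Du_\nu$. By the Hölder estimate they subconverge locally uniformly to some $v$. Let $L'$ be the constant coefficient operator determined by $P'$.

Fix $\eta>0$, and let a smooth $\varphi$ touch $\pm v^\alpha+\eta|v|^2$ strictly from above at an interior point. At nearby maximum points of $\pm v_\nu^\alpha+\eta|v_\nu|^2-\varphi$ we have
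$$(\partial_t-L_\nu)\varphi\le(\partial_t-L_\nu)\big(\pm v_\nu^\alpha+\eta|v_\nu|^2\big)\le-C^{-1}\eta|Dv_\nu|^2.$$
So $Dv_\nu$ is bounded at these points, and $Du_\nu=Dl_\nu+\epsilon_\nu Dv_\nu\to P'$ there. Hence $(\partial_t-L')\varphi\le0$ at the touching point.

Letting $\eta\to0$, both $v^\alpha$ and $-v^\alpha$ are viscosity subsolutions of $\partial_t-L'$. Thus $v$ is a smooth solution, and on $Z_\theta$ it is within $C\theta^2$ of an affine map of $x$, with $C$ independent of $\theta$. Choosing $C\theta\le\frac14$ gives a contradiction and proves the claim.

*Step 3.* If $e(r)\le\epsilon_0$, the best approximations $l_j$ on $Z_{\theta^jr}$ satisfy $|Dl_{j+1}-Dl_j|\le C2^{-j}e(r)$. Hence $|Du(x_0,t_0)-Dl_0|\le Ce(r)$. By Step 1, $e(r)\to0$ and $Dl_0\to P$ as $r\to\infty$. So $Du(x_0,t_0)=P$. ∎

**Proposition 4.** *Let $f$ solve (2) on $M\times[0,\tau)$, $\tau\le\infty$, and suppose that the matrices of $df$ in all orthonormal bases lie in a fixed admissible set. Then all derivatives of $f$ are bounded. If $\tau<\infty$, the solution extends past $\tau$. If $\tau=\infty$ and $|df|$ decays exponentially, then $f_t$ converges smoothly and exponentially fast to a constant.*

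*For $\tau<\infty$ the same holds if $h$ is multiplied by a smooth positive function of $t\in[0,\infty)$.*

*Proof.* If $\nabla df$ is bounded, then so is $\partial_tf$, and $df$ is Hölder continuous in space-time by interpolation. In coordinates, each component of $f$ then solves a scalar equation with Hölder coefficients and right side. Schauder estimates bound all derivatives.

If $\nabla df$ is unbounded, choose $(x_\nu,t_\nu)$ with
$$\mu_\nu=|\nabla df|(x_\nu,t_\nu)=\max_{M\times[0,t_\nu]}|\nabla df|\to\infty.$$
Take normal coordinates at $x_\nu$ and $f(x_\nu,t_\nu)$. Rescale both by $\mu_\nu$, and rescale $t-t_\nu$ by $\mu_\nu^2$. By the estimates just described, a subsequence converges smoothly to a Euclidean solution $u$ on $\{t\le0\}$ with $|D^2u|(0,0)=1$. A time-dependent factor in $h$ becomes constant in this limit. This contradicts Lemma 3.

Finally, if $df$ decays exponentially, then by interpolation so do all its derivatives, and hence so does $\partial_tf$. ∎

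## 3. Proof of Theorem A

Here $a=(1+x)^{-1}$. Put
$$s_i=\frac{\lambda_i^2}{1+\lambda_i^2},\qquad c_i=s_i(1-s_i),\qquad q=1-s_1-s_2=\frac{1-\lambda_1^2\lambda_2^2}{(1+\lambda_1^2)(1+\lambda_2^2)},$$
and $Q(t)=\min_Mq$. The map is area decreasing exactly when $Q>0$.

For $q_0>0$, the set $\{q\ge q_0\}$ is compact. It is admissible by Wang's formula ([Wa]; see also [SS, Section 3]). In Euclidean space, with $A$ the second fundamental form of the graph, that formula gives
$$(\partial_t-L)\log\sqrt{\det(1+T)}=-|A|^2-\sum_{i,j,k}\lambda_i\lambda_jA^i_{jk}A^j_{ik}\le-(1-\lambda_1\lambda_2)|A|^2.$$

For part (c) we allow the target metric $h_t=\beta e^{2\epsilon t}h$, and compute all quantities with respect to it. In (a) and (b), $\beta=1$ and $\epsilon=0$.

**Lemma 5.** *While $Q>0$, for almost every $t$ and at a point where $q=Q$,*
$$Q'\ge2F-2\epsilon(c_1+c_2),\qquad F=c_1R_1+c_2R_2.$$

*Proof.* We use the tensor $S$ of Tsui and Wang, the restriction of $g\oplus(-h_t)$ to the graph. Its eigenvalues are $S_i=1-2s_i$. Put $C_i=2\sqrt{c_i}$, so that $S_i^2+C_i^2=1$.

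Use the connection of the graph and evolving orthonormal frames. Then [TW, (3.7)], in the form given in [TTW, Sections 2–4] and [LTW, Lemma 3.1], reads
$$\Big(\frac d{dt}-\Delta\Big)S_{ii}=2\sum_{\alpha,k}(S_i+S_\alpha)(A^\alpha_{ik})^2+C_i^2(R_i-\epsilon),\qquad\nabla_kS_{ii}=-2C_iA^i_{ik}.$$
The $\epsilon$ term records that the scaling adds $\epsilon\lambda_i$ to $\partial_t\lambda_i$.

Now $2Q$ is the minimum of $S(X,X)+S(X',X')$ over orthonormal pairs $X,X'$. So $Q$ is locally Lipschitz, and where it is differentiable its derivative can be computed at any minimizing pair. At such a pair, $\Delta S_{11}+\Delta S_{22}\ge0$ and $C_1A^1_{1k}+C_2A^2_{2k}=0$.

Since $S_i+S_\alpha>0$ for $\alpha\ne i$, it suffices to check that $S_1(A^1_{1k})^2+S_2(A^2_{2k})^2\ge0$. This is clear if $S_1\ge0$. Otherwise $|S_1|<S_2$, so $C_1>C_2$ and $|A^1_{1k}|\le|A^2_{2k}|$, and the inequality follows. ∎

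### The curvature term

We have $R_i=\mathrm{Ric}_i-\sum_{k\ne i}s_kW_{ik}$ and $c_1-c_2=q(s_1-s_2)\ge0$. This gives the two identities on which the proof rests:
$$F=c_2(R_1+R_2)+q(s_1-s_2)R_1,\tag{4}$$
$$R_1+R_2=q(\mathrm{Ric}_1+\mathrm{Ric}_2)+(1-q)Y,\tag{5}$$
where
$$Y=\mathrm{Ric}_1+\mathrm{Ric}_2-W_{12}-\sum_{k=3}^\ell w_k(W_{1k}+W_{2k}),\qquad w_k=\frac{s_k}{s_1+s_2}\in[0,\tfrac12].$$
If $s_1=0$, take $w_k=0$.

The quantity $Y$ is affine in $(w_k)$. At a vertex of the cube $[0,\frac12]^{\ell-2}$, after relabelling the frame, it equals $\mathrm{Ric}_1+\mathrm{Ric}_2-\frac12(\Sigma_1^r+\Sigma_2^r)$ for some $r$. Hence (A) implies $Y\ge0$.

### Part (a): sufficiency

By (4) and (5), $F\ge-Cq$. So $Q(t)\ge Q(0)e^{-Ct}$, and Proposition 4 gives existence for all time.

### Part (a): necessity

Suppose that (A) fails for some $r$ and some frame at $(x_0,y_0)$. Define a linear map $P$ by $Pe_k=\lambda_kv_k$, where
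$$\lambda_1=\lambda_2=1,\qquad\lambda_3=\dots=\lambda_r=\mu<1,\qquad\lambda_k=0\quad(k>r).$$
By (5), $R_1+R_2<0$ for $\mu$ close to $1$.

In normal coordinates put $\tilde f(x)=Px+p(x)v_1$, with $p$ a homogeneous cubic. Then $\nabla d\tilde f(x_0)=0$. Because $\lambda_2>\lambda_3$, the quantity $J=\lambda_1\lambda_2$ is a smooth function of $T$ near $T(x_0)$, with differential $\frac12(dT_{11}+dT_{22})$ there. Thus
$$J=1+J_2(x)+\partial_1p(x)+O(|x|^3),$$
where $J_2$ is a quadratic form independent of $p$.

Choose $p$ with $\partial_1p=-J_2-\eta|x|^2$, where $\eta>0$ is small. Then $J\le1$ on a small ball $B_\delta(x_0)$. By (3), any flow whose initial map equals $\tilde f$ near $x_0$ satisfies
$$\partial_tJ(x_0,0)=-2\eta\sum_ka_k-(R_1+R_2)>0.\tag{6}$$

To obtain global maps, take a smooth $\psi\ge0$ supported in $[0,\delta)$, with $|\psi'|\le1$ and $\psi(\rho)=\rho$ near $0$. For $0<\theta\le1$ and unit vectors $u$, put
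$$\phi_\theta(\exp_{x_0}\rho u)=\exp_{x_0}(\theta\psi(\rho)u)\qquad(\rho<\delta),$$
and let $\phi_\theta=x_0$ outside $B_\delta(x_0)$.

For small $\delta$, Jacobi fields vanishing at $x_0$ have strictly increasing length on $[0,\delta]$. By the Gauss lemma, $\phi_\theta$ is then strictly length decreasing for $\theta<1$. So $\tilde f\circ\phi_\theta$ is area decreasing for $\theta<1$.

By (6), the flow of $\tilde f\circ\phi_1$ has $\lambda_1\lambda_2>1$ somewhere at a small positive time. By continuous dependence, so does the flow of $\tilde f\circ\phi_\theta$ for $\theta$ close to $1$.

### Part (b)

Let $\mathrm{Ric}_M\ge\gamma>0$. By (A), the inequality in (C) also holds for $r=2$. Summation by parts gives
$$\sum_{k=2}^\ell s_kW_{1k}=\sum_{r=2}^\ell(s_r-s_{r+1})\Sigma_1^r\le s_2(5\,\mathrm{Ric}_1+\mathrm{Ric}_2).$$
Inserting this and (5) into (4), we obtain
$$\begin{aligned}F/q&\ge s_2(1-s_2)(\mathrm{Ric}_1+\mathrm{Ric}_2)+(s_1-s_2)\big[(1-5s_2)\mathrm{Ric}_1-s_2\mathrm{Ric}_2\big]\\&=\big[qs_1+(s_1-2s_2)^2\big]\mathrm{Ric}_1+s_2(1-s_1)\mathrm{Ric}_2\\&\ge\gamma qs_1.\end{aligned}$$
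Since $2s_1\ge1-q$, Lemma 5 gives $Q'\ge\gamma Q^2(1-Q)$. So $Q$ is nondecreasing, and $1-Q$ and $|df|$ decay exponentially. Proposition 4 finishes the proof.

### Part (c)

Choose $\beta>1$ such that $f_0$ is still area decreasing into $(N,\beta h)$. Write (A) as $\mathcal N\le\mathcal M$, where $\mathcal N$ collects the terms $K^N$. By hypothesis, $\mathcal M>0$. For the target metric $\beta'h$ with $\beta'\ge\beta$, the slack in (A) is
$$\mathcal M-\mathcal N/\beta'\ge(1-1/\beta)\mathcal M.$$
Hence there are $\gamma,C>0$, independent of $t$ and of $\epsilon\ge0$, such that along the flow with target metric $h_t$,
$$Y\ge\gamma,\qquad\mathrm{Ric}_M\ge\gamma,\qquad R_1\ge\gamma-Cs_2.$$

By (5), $R_1+R_2\ge\gamma$. Since $s_2\le1-s_1$, identity (4) gives
$$F\ge\gamma c_1-Cq(s_1-s_2)s_2\ge c_1(\gamma-Cq).$$
Take $\epsilon=\gamma/4$. Then $Q'\ge c_1(\gamma-2CQ)$, so $Q\ge\min\{Q(0),\gamma/(2C)\}$.

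By Proposition 4 the flow exists for all time. Its differential is bounded with respect to $h_t$, so its Lipschitz constant with respect to $h$ tends to zero. The image eventually lies in a convex ball, and $f_0$ is null-homotopic. ∎

## 4. Proof of Theorem B

Now $a=(1+8x)^{-1/2}$. The constant $8$ makes $a(0)=3a(1)$, matching the factor $3$ in O'Neill's formula.

### The curvature term

Suppose that all $\lambda_k\le1$, and write $a_k=1-\frac23\theta_k$ with $\theta_k\in[0,1]$. Since $a_k\ge\frac13$,
$$a_k\lambda_k^2=\frac{1-a_k^2}{8a_k}\le\frac{1-a_k}2=\frac{\theta_k}3.$$
So for $i\le\ell$,
$$3R_i\ge3\,\mathrm{Ric}_i-\sum_{k\le\ell,\ k\ne i}\theta_k\big(2K^M_{ik}+(K^N_{ik})^+\big).$$

The right side is affine in $(\theta_k)$. It is therefore the average of its values at the vertices of the unit cube, weighted by products of the factors $\theta_k$ and $1-\theta_k$. At the origin its value is $3\,\mathrm{Ric}_i$. At a vertex with $r-1\ge1$ nonzero entries, its value is the slack in (B) for a relabelled frame. Hence
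$$R_i\ge\mathrm{Ric}_i\prod_{k\ne i}(1-\theta_k)\ge0.\tag{7}$$
If (B) is strict for $r<\ell$, the same average shows that
$$R_1=0\ \Longrightarrow\ \lambda_2=\dots=\lambda_\ell=1.\tag{8}$$

### The second-order terms

Fix $i$ and $c>0$. Put $X_{jk}=\lambda_if^i_{jk}$, which is symmetric in $j,k$, and $y_{jk}=f^j_{ik}$. Then $\nabla_kT_{ij}=X_{jk}+\lambda_jy_{jk}$. Define
$$\Gamma_{jk}(z)=a_ky_{jk}^2+2b_{jk}\lambda_jX_{jk}y_{jk}+a_k\big[2z\nabla_kT_{ij}-(c-\lambda_j^2)z^2\big].$$
By (3),
$$G_i=\sum_{j,k}\Gamma_{jk}(0)+\sum_{\alpha>m}\sum_ka_k(f^\alpha_{ik})^2.$$

Take $z_{jk}=X_{jk}(a_k-b_{jk}\lambda_j^2)/(ca_k)$. Completing the square in $y_{jk}$ gives
$$\Gamma_{jk}(z_{jk})=a_k\Big(y_{jk}+\lambda_jz_{jk}+\frac{\lambda_jb_{jk}}{a_k}X_{jk}\Big)^2+\frac1cE^c_{jk}X_{jk}^2,\tag{9}$$
where
$$E^c_{jk}=a_k-2b_{jk}\lambda_j^2-\frac{b_{jk}^2\lambda_j^2(c-\lambda_j^2)}{a_k}.$$
The next identity is the reason for the square root in (1).

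**Lemma 6.** *With $\xi=1/a_j$ and $\zeta=1/a_k$,*
$$E^c_{jk}+E^c_{kj}=\frac{(\xi\zeta-3)^2}{\xi^2\zeta^2(\xi+\zeta)}+(1-c)\,b_{jk}^2\big(\zeta\lambda_j^2+\xi\lambda_k^2\big).$$
*This is nonnegative for $c\le1$ and positive for $c<1$.*

*Proof.* The dependence on $c$ is clear, so let $c=1$. We have $\lambda_j^2=(\xi^2-1)/8$ and $b_{jk}=8/(\xi\zeta(\xi+\zeta))$. Therefore
$$\xi\zeta(\xi+\zeta)^2E^1_{jk}=\xi(\xi+\zeta)^2-2(\xi^2-1)(\xi+\zeta)+\xi^3-10\xi+\frac9\xi.$$
Add the same expression with $\xi$ and $\zeta$ interchanged, and divide by $\xi+\zeta$. The result is
$$(\xi+\zeta)^2-2(\xi^2+\zeta^2-2)+(\xi^2-\xi\zeta+\zeta^2)-10+\frac9{\xi\zeta}=\frac{(\xi\zeta-3)^2}{\xi\zeta}.$$
This proves the identity. For $c<1$, its second term vanishes only if $\lambda_j=\lambda_k=0$, and then $\xi\zeta=1\ne3$. ∎

### Part (a)

Choose $c$ with $(\operatorname{Lip}f_0)^2<c<1$. While $T<c$, put $u_i=(c-\lambda_i^2)^{-1}$ and
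$$\Psi=\operatorname{tr}(c-T)^{-1}-\frac mc=\frac1c\sum_i\lambda_i^2u_i.$$
By (3),
$$\tfrac12(\partial_t-L)\Psi=-\sum_iu_i^2\big(H_i+\lambda_i^2R_i\big),\qquad H_i=G_i+\sum_{j,k}a_ku_j(\nabla_kT_{ij})^2.$$
Since $u_jw^2\ge2zw-(c-\lambda_j^2)z^2$ for all real $w$ and $z$,
$$H_i\ge\sum_{j,k}\Gamma_{jk}(z_{jk})+\sum_{\alpha>m}\sum_ka_k(f^\alpha_{ik})^2.$$

By (9), Lemma 6 and the symmetry of $X$, we have $H_i\ge0$. If $H_i=0$, then $X=0$, hence $y=0$, and $f^\alpha_{ik}=0$ for all $\alpha,k$. So $\sum_iu_i^2H_i$ is a positive definite quadratic form in $\nabla df$. By compactness, the sets $\{T<c,\ \Psi\le\text{const}\}$ are admissible.

By (7) and the maximum principle, $\max\Psi$ does not increase. So $T$ stays uniformly below $c$, and the flow exists for all time by Proposition 4.

Since $\lambda_k^2<c<1$, inequality (7) gives $R_i\ge\gamma$ for some constant $\gamma>0$. As $u_i\ge1/c$, it follows that $(\partial_t-L)\Psi\le-2\gamma\Psi$. Thus $|df|$ decays exponentially, and Proposition 4 gives convergence.

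### Part (b)

Run the flow on a short interval $[0,t_0]$, and put $\Lambda=\lambda_1^2$. We use Andrews' refinement of the tensor maximum principle [An].

Let $\varphi$ be smooth and touch $\Lambda$ from above at $(x,t)$, $t>0$, on a backward neighbourhood of that point. Suppose first that $c=\Lambda(x,t)>0$. Take $i=1$ in the computation above. Keep $z_{jk}$ for $j\ge2$, but set $z_{1k}=0$. Since $X_{1k}=\lambda_1y_{1k}$ and $b_{1k}>0$, we still have
$$\Gamma_{1k}(0)=(a_k+2cb_{1k})y_{1k}^2\ge(a_k-2cb_{1k})y_{1k}^2=\tfrac1cE^c_{1k}X_{1k}^2.$$

Choose a time-independent vector field $V$ with $V=e_1$ and $\nabla_kV=\sum_jz_{jk}e_j$ at $x$. The function $\langle(T-\varphi)V,V\rangle$ is nonpositive and vanishes at $(x,t)$, where $(T-\varphi)e_1=0$. Applying $\frac12(\partial_t-L)$ there gives
$$0\le-G_1-\Lambda R_1-\tfrac12(\partial_t-L)\varphi-\sum_{j,k}a_k\big[2z_{jk}\nabla_kT_{1j}-(c-\lambda_j^2)z_{jk}^2\big].$$
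Consequently
$$\tfrac12(\partial_t-L)\varphi\le-\Lambda R_1-\sum_{j,k}E^\Lambda_{jk}(f^1_{jk})^2.\tag{10}$$
If instead $\Lambda(x,t)=0$, taking all $z_{jk}=0$ gives $(\partial_t-L)\varphi\le0$.

Where $\Lambda\ge1$, the right side of (10) is at most $C(\Lambda-1)$. This follows from Lemma 6, the boundedness of $df$ and $\nabla df$ on $[0,t_0]$, and (7) applied to the numbers $\min(\lambda_k,1)$. Comparing with $1+\eta e^{3Ct}$ and letting $\eta\to0$ gives $\Lambda\le1$.

It now follows from (7), (10) and Lemma 6 that $\Lambda$ is a viscosity subsolution of $\partial_t-L$. If $f_0$ is essential, part (a) forces $\max_M\Lambda(\cdot,t)=1$ for every $t$. By the strong maximum principle for viscosity subsolutions [DL], $\Lambda\equiv1$.

Taking $\varphi=1$ in (10) yields $R_1=0$ for $t>0$. By (8), $\lambda_1=\dots=\lambda_\ell=1$ for $t>0$, and by continuity also for $t=0$. ∎

## 5. Corollaries and comparison with earlier work

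### The earlier hypotheses imply those of Theorem A(b)

If $\mathrm{Ric}_M>0$, both (A) and (C) follow from
$$0\le2\,\mathrm{Ric}_1-\Sigma_1^r=\mathrm{Ric}_1+\sum_{k=r+1}^mK^M_{1k}-\sum_{k=2}^rK^N_{1k}\qquad(1\le r\le\ell).\tag{11}$$
The right side is bounded below as follows.

- Under (K1), by $(m-1)\sigma-(m-r)\sigma-(r-1)\sigma=0$.
- Under (K2), by $(2m-r-1)\kappa_M-(r-1)\tau_N$. This is affine in $r$ and nonnegative at $r=1$ and $r=\ell$.
- Under (K3), by $(\ell-r)(\kappa_M+\kappa_N)$. The case $r=1$ also gives $\mathrm{Ric}_M>0$.

The gain can be substantial. Let $M=S^d\times S^d$ with unit factors, and let $N$ be an $n$-sphere of curvature $\sigma$, with $3\le n<d$. The best of (K1)–(K3) requires $\sigma\le\frac{d-1}{n-1}$. Condition (11) holds for $\sigma\le\frac{2d-n-1}{n-1}$, because $W_{ik}\le1+\sigma$.

### Proof of Corollary 1

Put $V_{ik}=K^M_{ik}+\sigma$. Then
$$W_{ik}\le V_{ik},\qquad\sum_{k\ne i}V_{ik}\le2\,\mathrm{Ric}_i,\qquad V_{ik}+V_{jk}\ge0\quad(i,j,k\text{ distinct}).$$
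Discarding the nonnegative terms $V_{1k}+V_{2k}$ with $k>r$ proves (A), even with $V$ in place of $W$. In particular, $V_{12}\le\mathrm{Ric}_1+\mathrm{Ric}_2$.

If $r=m$, then $\Sigma_1^r\le2\,\mathrm{Ric}_1$. If $r<m$, then $V_{12},V_{1,r+1},\dots,V_{1m}$ are at least two numbers with nonnegative pairwise sums, so their total is nonnegative. Hence
$$\Sigma_1^r\le2\,\mathrm{Ric}_1+V_{12}\le3\,\mathrm{Ric}_1+\mathrm{Ric}_2.$$
Thus (C) holds, and Theorem A applies. ∎

### Proof of Corollary 2

The left side of (B) is at most $\max\mathrm{Ric}_N$, and the right side is at least $\min\mathrm{Ric}_M+2(m-r)\kappa_M$. So (B) holds, strictly for $r<n$, and Theorem B applies.

A Lipschitz map with constant less than $1$ is homotopic to a smooth one with the same property: mollify it in an isometric Euclidean embedding of $N$ and project back. This proves the general statement.

For (i), use the standard metrics, for which $\kappa_M=1$ and the fibrations are Riemannian submersions. The fibrations are essential, and the curvature hypothesis holds with equality:

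| $M\to N$ | $\mathrm{Ric}_M$ | $m-n$ | $\mathrm{Ric}_N$ |
|---|---|---|---|
| $S^{2k+1}\to\mathbb{CP}^k$ | $2k$ | $1$ | $2k+2$ |
| $S^{4k+3}\to\mathbb{HP}^k$ | $4k+2$ | $3$ | $4k+8$ |
| $S^{15}\to S^8(\frac12)$ | $14$ | $7$ | $28$ |
| $\mathbb{CP}^{2k+1}\to\mathbb{HP}^k$ | $4k+4$ | $2$ | $4k+8$ |

For (ii), rescale $S^n$ to have curvature $\frac{3m-2n-1}{n-1}$. ∎

## References

- [An] B. Andrews, *Pinching estimates and motion of hypersurfaces by curvature functions*, J. Reine Angew. Math. 608 (2007), 17–33.
- [ASS] R. Assimos, A. Savas-Halilaj, K. Smoczyk, *Graphical mean curvature flow with bounded bi-Ricci curvature*, arXiv:2201.05523.
- [DL] F. Da Lio, *Remarks on the strong maximum principle for viscosity solutions to fully nonlinear parabolic equations*, Commun. Pure Appl. Anal. 3 (2004).
- [DGS] D. DeTurck, H. Gluck, P. Storm, *Lipschitz minimality of Hopf fibrations and Hopf vector fields*, Algebr. Geom. Topol. 13 (2013), 1369–1412.
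- [HJW] S. Hildebrandt, J. Jost, K.-O. Widman, *Harmonic mappings and minimal submanifolds*, Invent. Math. 62 (1980).
- [LL] K.-W. Lee, Y.-I. Lee, *Mean curvature flow of the graphs of maps between compact manifolds*, Trans. Amer. Math. Soc. 363 (2011), 5745–5759.
- [LTW] M.-C. Lee, L.-F. Tam, J. Wan, *Rigidity of area non-increasing maps*, arXiv:2312.10940.
- [LW] M.-C. Lee, J. Wan, *Rigidity of contracting map using harmonic map heat flow*, arXiv:2306.12258.
- [Li] G. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.
- [PT] C. Peng, Z. Tang, *Dilatation of maps between spheres*, Pacific J. Math. 204 (2002).
- [SS] A. Savas-Halilaj, K. Smoczyk, *Homotopy of area decreasing maps by mean curvature flow*, arXiv:1302.0748.
- [Sa] O. Savin, *Viscosity solutions and the minimal surface system*, arXiv preprint, 2017.
- [TTW] C.-J. Tsai, M.-P. Tsui, M.-T. Wang, *A new monotone quantity in mean curvature flow implying sharp homotopic criteria*, arXiv:2301.09222.
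- [TW] M.-P. Tsui, M.-T. Wang, *Mean curvature flows and isotopy of maps between spheres*, Comm. Pure Appl. Math. 57 (2004), 1110–1126.
- [Wa] M.-T. Wang, *Long-time existence and convergence of graphic mean curvature flow in arbitrary codimension*, Invent. Math. 148 (2002), 525–543.
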